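\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\lra}{\longrightarrow}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ks}{\operatorname{ks}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cW}{\mathcal W}
\newcommand{\fD}{\mathfrak D}
\newcommand{\fF}{\mathfrak F}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fn}{\mathfrak n}
\newcommand{\KK}{\mathbb K}
\newcommand{\PP}{\mathbb P}
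\newcommand{\CC}{\mathbb C}
\newcommand{\bx}{\mathbf x}

\begin{document}

\title[Brill--Noether theory for arbitrary targets]{The Brill--Noether and Petri theorems for maps to an arbitrary variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth complex projective variety and $C$ a general curve of large genus $g$. We prove that every map $C\to X$ of degree $d$ is unobstructed, unless its image lies on a hypersurface section whose degree is bounded in terms of $d/g$ and $\dim X$. Apart from classes within $o(g)$ of the boundary, such non-degenerate maps exist in a movable class $\beta$ exactly when the minimal $\beta$-slope of $T_X$ is at least $g$. The case of Grassmannians leads to a non-existence theorem for semistable bundles of fixed rank $r$ with a fixed number $k>r$ of sections.
\end{abstract}
\maketitle

\section{Introduction}\label{intro}

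Let $C$ be a general smooth complex projective curve of genus $g$, and let $X\subset\PP^N$ be a smooth projective variety of dimension $n\ge1$. The maps $f:C\to X$ with $f_*[C]=\beta$ form a scheme whose expected dimension is
$$\chi(f^*T_X)=-K_X\cdot\beta+n(1-g).$$
This scheme is smooth of the expected dimension at $f$ if and only if $H^1(f^*T_X)=0$, in which case we call $f$ {\it unobstructed}. For maps to $\PP^n$ whose image lies in no hyperplane, the Brill--Noether theorem says which degrees occur (see \cite{acgh,gh}), and the Gieseker--Petri theorem \cite{gi} says that every such map is unobstructed. For other targets we have the following problem.

\begin{question}\label{q}
For which classes $\beta$ does there exist a suitably non-degenerate map $C\to X$? Is every such map unobstructed?
\end{question}

The existence problem is posed for arbitrary $X$ by Lian \cite[Section 1.1]{li}, who determines the degrees of the unobstructed non-degenerate maps to a smooth quadric. For surfaces, a theorem on the expected dimension is proved by Cela and Lian \cite{cl1} (see also \cite{ac}); they ask about smoothness and about toric varieties of higher dimension. Maps to blow-ups of projective space along linear subspaces correspond to linear series with secant spaces, for which see \cite{cl2,fa}. For a fixed curve and large degree there are general results in \cite{jlr,lrt}. Our aim is to answer Question \ref{q} for every $X$ when $g$ is large and the degree is comparable with $g$.

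We say that $f:C\to X$ is {\it $e$-non-degenerate} if every hypersurface of degree $e$ containing $f(C)$ contains $X$. This condition becomes stronger as $e$ increases. Our first result is the analogue of the Gieseker--Petri theorem. It concerns every map, and the bound on the genus depends only on $n$.

\begin{theorem}[{\bf Theorem \ref{petri}}]
There is an integer $g_0(n)$ such that, if $C$ is general of genus $g\ge g_0(n)$ and
$$e\ge2\,n!\left(1+\frac{6d}g\right)^{n-1},$$
then every $e$-non-degenerate map $C\to X$ of degree $d$ is unobstructed.
\end{theorem}

Some dependence of $e$ on $d/g$ is unavoidable (Remark \ref{sharp}).

To state the existence theorem, let $N_1(X)_{\mathbb Z}$ be the group of $1$-cycles modulo numerical equivalence. We define $P(X)\subset N_1(X)_{\mathbb R}$ to be the closed convex set of classes $\alpha$ such that
\begin{equation}\label{eqP}
\alpha\cdot D\ge0\quad\mbox{and}\quad\alpha\cdot c_1(Q)\ge\rk Q
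\end{equation}
for every effective divisor $D$ and every torsion-free quotient $Q$ of $T_X$. In other words, $\alpha$ is movable and the minimal $\alpha$-slope of $T_X$ is at least $1$.

\begin{theorem}[{\bf Theorem \ref{exist}}]
Let $\Sigma\subset N_1(X)_{\mathbb R}$ be compact. For all sufficiently large $e$ there is an integer $g_1$ with the following property. Let $C$ be general of genus $g\ge g_1$, and let $\beta\in N_1(X)_{\mathbb Z}$ satisfy $\beta/g\in\Sigma$.
\begin{enumerate}
\item[(i)] If $\Sigma$ is disjoint from $P(X)$, there is no $e$-non-degenerate map $C\to X$ of class $\beta$.
\item[(ii)] If $\Sigma$ lies in the interior of $P(X)$, the scheme of $e$-non-degenerate maps $C\to X$ of class $\beta$ is non-empty and smooth of the expected dimension.
\end{enumerate}
\end{theorem}

Among classes of degree $O(g)$, this leaves undecided only those within $o(g)$ of the boundary of $gP(X)$. For $X=\PP^n$ we have $P(X)=[\frac n{n+1},\infty)$, which gives the leading term of the classical bound. If $X\subset\PP^{n+1}$ is any smooth hypersurface of degree $a\le n+1$ and $n\ge3$, then $T_X$ is stable \cite{pw}, so the threshold degree is $\frac{ng}{n+2-a}+o(g)$.

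Since Theorem \ref{petri} is an exact vanishing statement, it can also give exact numerical results. Write
\begin{equation}\label{eqrho}
\rho(r,d,k):=r^2(g-1)+1-k(k-d+r(g-1))
\end{equation}
for the Brill--Noether number in rank $r$. Newstead \cite[Question 3.7]{ne} asks for the least degree of a semistable bundle of rank $r$ with $k$ sections on a general curve. Earlier lower bounds include those of \cite{bf} in rank $2$ and \cite{fl} in arbitrary rank; see \cite{ne} for a survey. By studying maps to Grassmannians, we obtain the following bound.

\begin{theorem}[{\bf Theorem \ref{bn}}]
Fix $k>r\ge1$, put $h=\gcd(r,k)$, and let $C$ be general of sufficiently large genus. If $C$ has a semistable bundle of rank $r$ and degree $d$ with $h^0\ge k$, then
$$\rho(r,d,k)\ge0\quad\mbox{or}\quad\rho\left(\frac rh,\left\lfloor\frac dh\right\rfloor,\frac kh\right)\ge0.$$
\end{theorem}

The second alternative cannot be omitted, as direct sums of line bundles with $\rho=0$ show.

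The proof of Theorem \ref{petri} starts from the observation of Arbarello and Cornalba \cite{ac} that, on a general curve, a section of $K_C\otimes f^*\Omega_X$ annihilates $df$. We combine this with a bound on sections of semistable bundles; Clifford-type bounds are used to constrain deformations in a related way in \cite{ll}. An obstruction then produces a foliation of rank about $2g$ or more on a cover of $\mathcal M_g$. The curves in a leaf sweep out a proper subvariety of $X$, whose degree we bound by a count of jets of the kind used in \cite{bm,bo}.

In Section \ref{review} we collect the facts on bundles that we need. Theorem \ref{petri} is proved in Section \ref{secpetri} and Theorem \ref{exist} in Section \ref{secexist}. Section \ref{secgr} deals with Grassmannians.

Notation: Varieties are irreducible. For a bundle $E$ on a curve, $\mu(E)$ is its slope, and $\mu_{\max}(E)$ and $\mu_{\min}(E)$ are its largest and smallest Harder--Narasimhan slopes, with $\mu_{\min}(0)=+\infty$. We denote by $E_+$ the step of the Harder--Narasimhan filtration formed by the slopes greater than $g-1$.

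\section{Review of bundles on curves}\label{review}

In characteristic $0$, both $\mu_{\max}$ and $\mu_{\min}$ are additive under tensor products. We use this without comment.

We call a complex curve $C$ of genus $g\ge2$ {\it generic} if its moduli point lies in no proper closed subset of $\mathcal M_g$ defined over $\overline{\mathbb Q}$. For an algebraically closed field $\Bbbk\subset\CC$, we put
$$c(C/\Bbbk):=3g-3-\operatorname{trdeg}_\Bbbk\Bbbk([C]).$$

\begin{remark}\label{facts}
We need the following standard facts.
\begin{enumerate}
\item If $C$ is generic, then $c(C/\Bbbk)\le\operatorname{trdeg}_{\mathbb Q}\Bbbk$. If $\Bbbk$ is countable, a very general curve is generic and has $c(C/\Bbbk)=0$.
\item If $C$ is generic and $C\to Z$ is a map of degree at least $2$ to a smooth curve, then $Z=\PP^1$ and the degree is at least $g/2$. This follows by counting branch points.
\item The curves having a semistable bundle of given rank and degree with $h^0\ge k$ form a closed subset of $\mathcal M_g$ defined over $\mathbb Q$. This follows from semicontinuity and the properness of the relative moduli space of semistable bundles.
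\item Let $F$ be a field. A subspace of $F^l$ which is stable under a set of derivations of $F$ is defined over their field of constants, as one sees from its reduced echelon basis.
\end{enumerate}
\end{remark}

The next lemma is a mean value estimate of the type familiar from limit multiplicity formulas \cite{dw}.

\begin{lemma}\label{cliff}
There is a function $\eta(g)=o(g)$ such that, for every bundle $E$ on a generic curve of genus $g$,
$$h^0(E/E_+)\le\eta(g)\rk E\quad\mbox{and}\quad h^1(E_+)\le\eta(g)\rk E.$$
\end{lemma}

\begin{proof}
By Serre duality and the Harder--Narasimhan filtration, it suffices to bound $h^0(E)$ for $E$ semistable of slope at most $g-1$. By Remark \ref{facts}(3), we may do this on any one curve of genus $g$, and we may then assume that $E$ is stable. By \cite[Theorem 1.1]{ks}, we can choose a curve in each genus so that the length $\ell$ of its shortest closed hyperbolic geodesic tends to infinity with $g$.

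Give $E$ a Hermitian metric of constant central curvature \cite{do}. Uniformise the curve by the unit disc, with $0$ lying over a given point $x$. In a suitable holomorphic trivialisation, a section $s$ becomes a holomorphic vector function $u$ with
$$|s|^2=\|u(z)\|^2(1-|z|^2)^a,\qquad a=\mu(E)/(g-1)\le1.$$
The disc $|z|<\tanh(\ell/4)$ embeds in the curve, and the area form is $4(1-|z|^2)^{-2}$ times the Euclidean one. Since $\|u\|^2$ is subharmonic,
$$\int_C|s|^2\ge8\pi\log\cosh(\ell/4)\,|s(x)|^2.$$
Evaluation at $x$ has rank at most $\rk E$. So an orthonormal basis $s_i$ of $H^0(E)$ satisfies $\sum|s_i(x)|^2\le\rk E/(8\pi\log\cosh(\ell/4))$. Integrating over the curve, which has area $4\pi(g-1)$, gives the result with $\eta(g)=(g-1)/(2\log\cosh(\ell/4))$.
\end{proof}

\section{$H^1(f^*T_X)$ and the Petri theorem}\label{secpetri}

We prove a statement in which the target may depend on $C$ through a bounded number of parameters. This extra generality is needed in Section \ref{secgr}.

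\begin{proposition}\label{main}
Fix $n\ge1$ and $c\ge0$, and let $C$ be generic of genus $g\ge g_0(n,c)$. Let $\Bbbk\subset\CC$ be algebraically closed with $c(C/\Bbbk)\le c$. Let $X$ be a smooth $\Bbbk$-variety of dimension $n$, $L$ a line bundle on $X$, and $U\subset H^0(X,L)$ a finite-dimensional subspace. Suppose that $f:C\to X_\CC$ has $\delta:=\deg f^*L\ge0$ and
\begin{equation}\label{eqhyp}
\rk\big(U_\CC\lra H^0(C,f^*L)\big)>2\left(1+\frac{6\delta}g\right)^{n-1}.
\end{equation}
Then $h^1(f^*T_X)\le c$.
\end{proposition}

We first set up the notation for the proof. We regard $C$ and $f$ as defined over an algebraically closed field $\KK\subset\CC$ of finite transcendence degree over $\Bbbk$, and put $F=\KK(C)$. A subscript $F$ denotes the generic fibre of a sheaf. Let $\fD=\operatorname{Der}_\Bbbk(\KK)$, and let $\cA$ be the sheaf of $\Bbbk$-derivations of $\cO_C$. There is an exact sequence
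\begin{equation}\label{eqA}
0\lra T_C\lra\cA\lra\fD\otimes_\KK\cO_C\lra0.
\end{equation}
Its connecting map $\ks:\fD\to H^1(T_C)$ is the Kodaira--Spencer map, which has corank at most $c$ by generic smoothness. Since $X$ is defined over $\Bbbk$, the differential $df:T_C\to f^*T_X$ extends to $\cA$.

Choose an open subset of $X$ which meets $f(C)$, carries \'etale coordinates, and trivialises $L$, all over $\Bbbk$. Let $\bx=(x_1,\dots,x_n)\in F^n$ be the pullback of the coordinates. Then $(f^*T_X)_F=F^n$, and the extension of $df$ is $\xi\mapsto\xi(\bx)$. By \eqref{eqhyp}, $f$ is not constant, so we can assume that $z:=x_1\notin\KK$. We extend each $v\in\fD$ to $F$ by setting $v(z)=0$. These extensions preserve brackets and commute with $\partial_z$.

By a {\it foliation} we mean a $\KK$-subspace $\fF\subset\fD$ closed under brackets. The inverse image $\cA_\fF\subset\cA$ of $\fF\otimes\cO_C$ is then also closed under brackets. We shall use the following identity several times. If $\xi,\xi'$ are derivations of $F$ with $\sum a_j\xi(y_j)=\sum a_j\xi'(y_j)=0$, then
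\begin{equation}\label{eqbr}
\sum a_j[\xi,\xi'](y_j)=\sum\big(\xi'(a_j)\xi(y_j)-\xi(a_j)\xi'(y_j)\big).
\end{equation}
Our foliations will be the classical Cauchy characteristics of Pfaffian systems.

\begin{lemma}\label{cauchy}
Let $\fF$ be a foliation, $\mathbf y\in F^l$, and $S\subset F^l$ an $F$-subspace. Put
$$D=\{v\in\fF\,|\,v(\mathbf y)\in S\}.$$
If $D$ has codimension $b$ in a $\KK$-subspace containing $[D,D]$, then $D$ contains a foliation of codimension at most $(l^2+l)b$ in $D$.
\end{lemma}

\begin{proof}
The bracket induces a $\KK$-bilinear map $D\times D\to\fF/D$. Its kernel $\fF'=\{v\in D\,|\,[v,D]\subset D\}$ is a foliation by the Jacobi identity.

Define $S$ by $l$ equations $\sum_ja_{ij}u_j=0$, and put $\psi(v)=(v(y_j),v(a_{ij}))\in F^{l+l^2}$. Choose $w_1,\dots,w_q\in D$, with $q\le l^2+l$, so that the $\psi(w_i)$ have the same $F$-span as $\psi(D)$. By \eqref{eqbr}, the condition $[v,w]\in D$ is the vanishing of certain $F$-bilinear forms in $\psi(v)$ and $\psi(w)$. So $v\in D$ belongs to $\fF'$ if and only if $[v,w_i]\in D$ for all $i$. Each of these conditions has codimension at most $b$.
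\end{proof}

For $\mathbf y\in F^l$ with $y_1=z$, let $T(\fF,\mathbf y)$ be the image of $\cA_\fF\to F^l$, $\xi\mapsto\xi(\mathbf y)$. This is a vector bundle of rank at most $l$ containing $T_C$. Let $\overline T(\fF,\mathbf y)$ be its quotient by the saturation of $T_C$. The map $\mathbf u\mapsto\mathbf u-u_1\partial_z\mathbf y$ identifies $\overline T(\fF,\mathbf y)$ with the $\cO_C$-submodule of $F^l$ generated by the $v(\mathbf y)$ with $v\in\fF$.

In what follows $l\le2n$, and all terms $o(g)$ are bounded by functions of $g$, $n$ and $c$ alone. Call a foliation {\it large} if its codimension in $\fD$ is at most $g+o(g)$.

\begin{lemma}\label{shrink}
Let $\fF$ be a large foliation and $\mathbf y$ as above. There is a large foliation $\fF'\subset\fF$ such that $\mu_{\min}(\overline T(\fF',\mathbf y))>g-1$ and every quotient bundle $R$ of $T(\fF',\mathbf y)$ satisfies
\begin{equation}\label{eqquot}
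\deg R\ge(\rk R-1)g-o(g).
\end{equation}
\end{lemma}

\begin{proof}
Put $\overline T=\overline T(\fF,\mathbf y)$ and suppose that $\overline T_+\ne\overline T$. The kernel of $\fF\to H^0(\overline T/\overline T_+)$ has codimension $o(g)$ in $\fF$ by Lemma \ref{cliff}. By Lemma \ref{cauchy}, it contains a foliation of codimension $o(g)$ in $\fF$. Replacing $\fF$ by this foliation lowers the rank of $\overline T$. After at most $l$ steps, we obtain a large $\fF'$ for which $\overline T=\overline T_+$.

The map $H^1(T_C)\to H^1(T(\fF',\mathbf y))$ factors through $H^1(\cA_{\fF'})$, so it kills $\ks(\fF')$. Its cokernel is $H^1(\overline T)$, which has dimension $o(g)$ by Lemma \ref{cliff}. Hence
$$h^1(R)\le h^1(T(\fF',\mathbf y))\le g+o(g),$$
and \eqref{eqquot} follows from Riemann--Roch.
\end{proof}

\begin{lemma}\label{obs}
Suppose that $\kappa:f^*T_X\to K_C$ is non-zero and vanishes on $df(T_C)$. Then there is a large foliation $\fF$ with $\rk T(\fF,\bx)\le n-1$.
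\end{lemma}

\begin{proof}
Write $\kappa(\mathbf u)=(\sum a_ju_j)\,dz$ at the generic point, and put $\mathbf y=(\bx,\mathbf a)\in F^{2n}$. The composite $\cA\to f^*T_X\to K_C$ vanishes on $T_C$, so it defines a linear map
$$\theta:\fD\lra H^0(K_C),\qquad\theta(v)=\sum a_jv(x_j)\,dz.$$
Its kernel $D_1$ has codimension at most $g$.

Let $S\subset F^{2n}$ be the bundle generated by the $v(\mathbf y)$ with $v\in D_1$. By \eqref{eqbr}, there is an alternating form on $S_F$ taking the value $\theta([v,w])$ on $v(\mathbf y),w(\mathbf y)$. These values are regular differentials, so the form is a homomorphism $\bigwedge^2S\to K_C$. It vanishes on $\bigwedge^2S_+$, whose slopes exceed $2g-2$.

Now put $D_2=\{v\in\fD\,|\,v(\mathbf y)\in(S_+)_F\}$. We have $D_2\subset D_1$, because $S_F$ lies in the hyperplane $\sum_{j\le n}a_ju_j=0$. We have just shown that $[D_2,D_2]\subset D_1$, and
$$\dim D_1/D_2\le h^0(S/S_+)=o(g).$$
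By Lemma \ref{cauchy}, $D_2$ contains a large foliation $\fF$. Finally, $T(\fF,\bx)\subset\ker\kappa$.
\end{proof}

Evaluation of sections gives a non-zero map $\sigma:f^*L^{-1}\to U^*\otimes_\Bbbk\cO_C$. The sheaf $\cA$ acts on the target through the second factor. The next lemma bounds the span of the derivatives of $\sigma$ in positive directions.

\begin{lemma}\label{jets}
Let $\cG\subset\cA$ be a subbundle closed under brackets. Suppose that its image $G$ in $f^*T_X$ has rank $s$ and $\mu_{\min}(G)\ge g/3$. Then the image of $\sigma$ lies in a $\cG$-stable subbundle $\cW\subset U^*\otimes\cO_C$ with
$$\rk\cW\le2(1+6\delta/g)^s\quad\mbox{and}\quad\deg\cW^*\le\delta\rk\cW.$$
\end{lemma}

\begin{proof}
Let $\cW_j$ be the subbundle spanned generically by the derivatives of $\sigma$ along $\cG$ of order at most $j$. Put $\cW_{-1}=0$ and $\cW=\bigcup\cW_j$. Since $\cG$ is closed under brackets, differentiation gives generically surjective maps
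\begin{equation}\label{eqsym}
S^j\cG\otimes f^*L^{-1}\lra\cW_j/\cW_{j-1}.
\end{equation}
We claim that these factor through $S^jG\otimes f^*L^{-1}$.

Let $\mathcal R=\ker(\cG_F\to G_F)$. After renumbering the coordinates, we can find $\xi_1,\dots,\xi_s\in\cG_F$ with $\xi_i(x_j)=\delta_{ij}$ for $i,j\le s$. Then $\mathcal R$ consists of the elements of $\cG_F$ killing $x_1,\dots,x_s$, so $[\mathcal R,\xi_i]\subset\mathcal R$. The field of constants of $\mathcal R$ is therefore stable under the $\xi_i$. It also contains the coordinates of $\sigma$ in the chosen trivialisation of $L$. By induction on $j$, the space $(\cW_j)_F$ is spanned by iterated derivatives of $\sigma$ along the $\xi_i$, and these are killed by $\mathcal R$. So $(\cW_j)_F$ is stable under $\mathcal R$, which proves the claim.

Put $w_j=\rk(\cW_j/\cW_{j-1})$ and $w=\rk\cW$. Since $\cW$ is a subbundle of a trivial bundle,
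$$0\ge\deg\cW\ge\sum_jw_j\left(\frac{jg}3-\delta\right)\ge-w\delta.$$
This gives the bound on the degree, and also $\sum jw_j\le3w\delta/g$. Hence the terms with $j\le6\delta/g$ account for at least half of $w$. Their sum is at most the number of monomials of degree $\le6\delta/g$ in $s$ variables, which is at most $(1+6\delta/g)^s$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{main}]
The map $H^1(T_C)\to H^1(f^*T_X)$ kills $\ks(\fD)$, so it suffices to prove that it is surjective. If it is not, Serre duality gives a map $\kappa$ as in Lemma \ref{obs}. We then obtain a large foliation $\fF_1$ satisfying the conclusions of Lemma \ref{shrink} for $\bx$, such that $T_1:=T(\fF_1,\bx)$ has rank at most $n-1$. We derive a contradiction to \eqref{eqhyp}.

{\it Case 1: $\mu_{\min}(T_1)\ge g/3$.} Apply Lemma \ref{jets} to $\cG=\cA_{\fF_1}$. The bundle $\cW$ is stable under $\partial_z$, so it is a constant subbundle by Remark \ref{facts}(4). The rank in \eqref{eqhyp} is then at most $\rk\cW\le2(1+6\delta/g)^{n-1}$.

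{\it Case 2: $\mu_{\min}(T_1)<g/3$.} By \eqref{eqquot}, the last Harder--Narasimhan quotient of $T_1$ is a line bundle $Q$, of degree less than $g/3$. It is not a quotient of $\overline T(\fF_1,\bx)$, so $T_C\to Q$ is non-zero.

Identify $Q_F$ with $F$, and write the map $T_1\to Q$ as $\mathbf u\mapsto\sum b_ju_j$. Apply Lemma \ref{shrink} to $\fF_1$ and $\mathbf y=(\bx,\mathbf b)$ to obtain $\fF_2\subset\fF_1$. Put
$$\cG=\ker(\cA_{\fF_2}\to Q),\qquad G_2=\ker(T(\fF_2,\mathbf y)\to Q).$$
For a subbundle $G'\subset G_2$, applying \eqref{eqquot} to $T(\fF_2,\mathbf y)/G'$ gives
$$\deg(G_2/G')\ge g\rk(G_2/G')-g/3-o(g).$$
So $\mu_{\min}(G_2)\ge g/2$. By \eqref{eqbr}, the map $\bigwedge^2\cG\to Q$ induced by the bracket factors through $\bigwedge^2G_2$, and it therefore vanishes. Thus $\cG$ is closed under brackets. Its image in $f^*T_X$ is a quotient of $G_2$ contained in $\ker(T_1\to Q)$. Lemma \ref{jets} now gives a $\cG$-stable bundle $\cW$ with
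\begin{equation}\label{eqW}
\rk\cW\le2(1+6\delta/g)^{n-2}.
\end{equation}

Let $F_0\subset F$ be the field of constants of $\cG_F$, and let $F_1=\KK F_0$. By Remark \ref{facts}(4), $\cW_F$ is defined over $F_0$. We claim that $F_1\ne F$.

Otherwise $F=\KK(t_1,\dots,t_q)$ with $t_i\in F_0$. Since $T_C\to Q$ is non-zero, each $v\in\fF_2$ has an extension $v+\lambda\partial_z\in\cG_F$, and this kills the $t_i$. So the ideal of relations among the $t_i$ is stable under the action of $\fF_2$ on coefficients. By Remark \ref{facts}(4), $C$ is then defined over the algebraically closed field of constants of $\fF_2$ in $\KK$. Hence $\ks(\fF_2)=0$. This is impossible, because $\dim\ks(\fF_2)\ge2g-o(g)$.

If $F_1=\KK$, then $\cW$ is constant and we conclude as in Case 1. If not, then by Remark \ref{facts}(2), $\cW$ is the pullback of a subbundle $\cW'\subset U^*\otimes\cO_{\PP^1}$ under a map $C\to\PP^1$ of degree at least $g/2$. The map in \eqref{eqhyp} factors through $H^0(\PP^1,\cW'^*)$. As $\cW'^*$ is generated, this space has dimension
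$$\rk\cW+\deg\cW'^*\le(1+2\delta/g)\rk\cW.$$
Together with \eqref{eqW}, this contradicts \eqref{eqhyp}.
\end{proof}

We return to a smooth complex projective variety $X\subset\PP^N$ of dimension $n$.

\begin{theorem}\label{petri}
There is an integer $g_0(n)$ such that, if $C$ is general of genus $g\ge g_0(n)$ and
\begin{equation}\label{eqe}
e\ge2\,n!\left(1+\frac{6d}g\right)^{n-1},
\end{equation}
then every $e$-non-degenerate map $C\to X$ of degree $d$ is unobstructed.
\end{theorem}

\begin{proof}
Take $e$ minimal subject to \eqref{eqe}. For given $g$ and $d$, the curves for which the conclusion fails form a constructible subset of $\mathcal M_g$. So it suffices to treat a very general curve. Choose a countable algebraically closed field $\Bbbk$ over which $X$ is defined; then $c(C/\Bbbk)=0$.

Let $L=\cO_X(e)$ and let $U$ be the space of restrictions of forms of degree $e$. A finite linear projection to $\PP^n$ shows that $\dim U\ge\binom{e+n}n$. If $f$ is $e$-non-degenerate, $U_\CC$ injects into $H^0(f^*L)$. By \eqref{eqe},
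\begin{equation}\label{eqcount}
\binom{e+n}n>\frac{e^n}{n!}\ge2\left(1+\frac{6ed}g\right)^{n-1},
\end{equation}
so Proposition \ref{main} applies with $c=0$.
\end{proof}

\begin{remark}\label{sharp}
No value of $e$ works for all degrees. The blow-up $X$ of $\PP^2$ at nine very general points contains $(-1)$-curves of arbitrarily large degree. A map from $C$ onto such a curve is obstructed, since $f^*T_X$ has a quotient line bundle of negative degree. It is $e$-non-degenerate as soon as the $(-1)$-curve has degree greater than $e\deg X$.
\end{remark}

\section{$P(X)$ and the existence of maps}\label{secexist}

We construct maps by gluing many copies of a few fixed curves. The first step is an approximate restriction theorem for movable classes. The variational argument in its proof follows \cite{bdpp,lx}.

\begin{lemma}\label{restr}
Let $\alpha$ be an interior point of $P(X)$. There exist a smooth projective curve $D$, a map $u:D\to X$ and a real number $t>0$ such that $u_*[D]/t$ is arbitrarily close to $\alpha$ and $\mu_{\min}(u^*T_X)>t$.
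\end{lemma}

\begin{proof}
For $n=1$ take $D=X$, so suppose that $n\ge2$. Choose $\lambda>1$ with $\alpha/\lambda\in P(X)$. The pseudoeffective classes $L$ with $\alpha\cdot L\le1$ form a compact set; let $v>0$ be the maximum of the volume on this set. Fix a small $\epsilon>0$. By Fujita approximation \cite[Theorem 11.4.4]{la}, there are a smooth projective model $\pi:X'\to X$ and an ample $\mathbb Q$-divisor $A$ on $X'$ with
$$\alpha\cdot\pi_*A\le1,\qquad A^n\ge(1-\epsilon^2)v.$$

Let $B$ be a nef class on any smooth model dominating $X'$, let $B_X$ be its pushforward to $X$, and suppose that $b=\alpha\cdot B_X>0$. We omit pullbacks from the notation. For $\tau=\pm\epsilon/b$, we have
$$A^n+n\tau A^{n-1}\cdot B\le\vol(A+\tau B)\le\vol(\pi_*A+\tau B_X)\le v(1\pm\epsilon)^n.$$
For $\tau<0$, the first inequality is Siu's \cite[Theorem 2.2.15 and Example 2.2.33]{la}. Using both signs, we obtain
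\begin{equation}\label{eqnef}
A^{n-1}\cdot B=v\,(1+O(\epsilon))\,\alpha\cdot B_X,
\end{equation}
where the implied constant depends only on $n$. By continuity this holds for all nef $B$. In particular, $\pi_*A^{n-1}/v$ tends to $\alpha$ as $\epsilon\to0$.

Fix an ample $H$ on $X$ with $T_X\otimes H$ generated. Let $Q'$ be a torsion-free quotient of $\pi^*T_X$ of rank $q>0$. It determines a torsion-free quotient $Q$ of $T_X$ and, on some model dominating $X'$, a quotient bundle $Q''$ of the pullback of $T_X$. The class $B=c_1(Q''\otimes H)$ is nef, and its pushforwards to $X'$ and $X$ are $c_1(Q')+qH$ and $c_1(Q)+qH$. Applying \eqref{eqnef} to $B$ and to $H$ gives
$$\frac{A^{n-1}\cdot c_1(Q')}{qv}\ge(1-O(\epsilon))(\lambda+\alpha\cdot H)-(1+O(\epsilon))\,\alpha\cdot H.$$
For small $\epsilon$, all the Harder--Narasimhan slopes of $\pi^*T_X$ with respect to $A$ therefore exceed $v$. By the Mehta--Ramanathan theorem \cite{mr}, we can take $D$ to be a general complete intersection of $n-1$ members of $|aA|$, for $a$ large and divisible, and $t=a^{n-1}v$.
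\end{proof}

Next we use Frobenius to increase the degree while keeping the genus fixed. This device goes back to Mori, and is applied to curves of higher genus in \cite{kst} and \cite[Section 3]{jlr}.

\begin{lemma}\label{frob}
Suppose that $u:D\to X$ satisfies $\mu_{\min}(u^*T_X)>t>0$. For every sufficiently large prime $p$, there are a smooth curve $D'$ of the same genus as $D$, a map $w:D'\to X$ of class $p\,u_*[D]$, and distinct points $x_1,\dots,x_m\in D'$ with $m=\lceil pt\rceil+1$, such that
\begin{equation}\label{eqint}
H^1(w^*T_X(-x_1-\dots-x_m))=0.
\end{equation}
\end{lemma}

\begin{proof}
Spread out $X$, $u$, the Harder--Narasimhan filtration of $u^*T_X$, and line bundles spanning $N^1(X)_{\mathbb R}$, over a finitely generated ring $R\subset\CC$. We may assume that the filtration remains the Harder--Narasimhan filtration on every fibre.

In a geometric fibre of characteristic $p$, compose $u$ with the linear Frobenius morphism to obtain $w$. By \cite[Theorem 3.1]{su}, the slopes of the Frobenius pullback of a semistable bundle of rank at most $n$ differ by at most $2n\,g(D)$. Hence, for large $p$,
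$$\mu_{\min}(w^*T_X)\ge p\,\mu_{\min}(u^*T_X)-2n\,g(D)>m+2g(D)-2,$$
and \eqref{eqint} holds. The open stack of pointed maps satisfying \eqref{eqint} is smooth over $R$. The component containing our point therefore dominates $\operatorname{Spec}R$, and it has a complex point lying over $R\subset\CC$. This point has the required genus and class.
\end{proof}

\begin{theorem}\label{exist}
Let $\Sigma\subset N_1(X)_{\mathbb R}$ be compact. For all sufficiently large $e$ there is an integer $g_1$ with the following property. Let $C$ be general of genus $g\ge g_1$, and let $\beta\in N_1(X)_{\mathbb Z}$ satisfy $\beta/g\in\Sigma$.
\begin{enumerate}
\item[(i)] If $\Sigma$ is disjoint from $P(X)$, there is no $e$-non-degenerate map $C\to X$ of class $\beta$.
\item[(ii)] If $\Sigma$ lies in the interior of $P(X)$, the scheme of $e$-non-degenerate maps $C\to X$ of class $\beta$ is non-empty and smooth of the expected dimension.
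\end{enumerate}
\end{theorem}

\begin{proof}
By compactness, we can take $\Sigma$ to be a small neighbourhood of a single class $\alpha$. Since $d/g$ is bounded, Theorem \ref{petri} applies for large $e$.

(i) Choose $D$ or $Q$ for which $\alpha$ violates \eqref{eqP}. For large $e$, the image of an $e$-non-degenerate map $f$ lies neither in $D$ nor in the locus where $Q$ fails to be locally free. In the first case, $\beta\cdot D\ge0$. In the second, $Q_C=f^*Q/\mbox{torsion}$ is a quotient of $f^*T_X$, so $H^1(Q_C)=0$. There is a non-zero map $\det Q_C\to f^*\det Q$, whence
$$\beta\cdot c_1(Q)\ge\deg Q_C\ge(g-1)\rk Q.$$
Either conclusion is impossible when $g$ is large and $\beta/g$ is close to $\alpha$.

(ii) Only the non-emptiness remains to be proved. Choose a basis $\alpha_1,\dots,\alpha_l$ of $N_1(X)_{\mathbb R}$, contained in the interior of $P(X)$, such that
$$\alpha=\sum c_i\alpha_i,\qquad c_i>0,\qquad\sum c_i>1.$$
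By Lemma \ref{restr}, we can assume that $\alpha_i=u_{i*}[D_i]/t_i$ with $\mu_{\min}(u_i^*T_X)>t_i$. Lemma \ref{frob} gives maps $w_i:D'_i\to X$ of class $pt_i\alpha_i$, with $m_i=\lceil pt_i\rceil+1$ marked points. We fix $p$ so large that
\begin{equation}\label{eqp}
\sum\frac{c_i\,g(D_i)}{pt_i}<1\quad\mbox{and}\quad m_i\ge h^0(\cO_{\PP^N}(e))\ \mbox{ for all }i.
\end{equation}

Call a one-pointed map satisfying \eqref{eqint} a {\it tail}. Since $T_X$ has positive minimal $\alpha$-slope, $X$ is rationally connected \cite[Theorem 1.1]{cp}. So every point lies on a very free rational curve \cite[IV.3.9]{ko}. If enough such curves are attached to any map from a smooth curve, a subcomb can be smoothed to a tail \cite[II.7.9 and II.7.10]{ko}. It follows that the classes of tails generate $N_1(X)_{\mathbb Z}$. The classes $pt_i\alpha_i$ generate a subgroup of finite index, and we represent each coset by a fixed sum of classes of tails.

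By \eqref{eqint}, evaluation at the marked points is smooth at each of our finitely many maps. Take general points $y_1,\dots,y_m\in X$, where $m=\max m_i$. After a deformation preserving \eqref{eqint}, we can assume that each map sends its $j$th marked point to $y_j$. By \eqref{eqp}, the $w_i$ are then $e$-non-degenerate.

Now let $g$ be large and $\beta/g$ close to $\alpha$. We can write
$$\beta=\beta_0+\sum b_ipt_i\alpha_i,$$
where $\beta_0$ is one of the chosen sums and the $b_i$ are integers. Then $b_ipt_i/g$ is close to $c_i$; in particular, $b_i>0$. Take the tails making up $\beta_0$, together with $b_i$ copies of each $w_i$. Take also $m$ copies $R_1,\dots,R_m$ of $\PP^1$, with $R_j$ contracted to $y_j$. Attaching all the $j$th marked points to distinct points of $R_j$ gives a connected nodal curve of genus at least
$$\sum b_i(m_i-1)-m+1\ge\sum b_ipt_i-m\ge g.$$
If we keep only the nodes in a spanning tree of its dual graph, the genus is $\sum b_ig(D_i)+O(1)$, which is at most $g$ by \eqref{eqp}. So, by keeping a suitable set of nodes, we obtain a connected nodal curve $C_0$ of genus exactly $g$ and a map $f_0:C_0\to X$ of class $\beta$.

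The bundle $f_0^*T_X$ is trivial on each $R_j$. The kernel of its restriction to $\bigcup R_j$ has no $H^1$, by \eqref{eqint}. Hence $H^1(f_0^*T_X)=0$, and $f_0$ extends, \'etale locally, over a versal deformation of $C_0$. Since $e$-non-degeneracy is an open condition, the general curve of genus $g$ has an $e$-non-degenerate map of class $\beta$.
\end{proof}

\section{Maps to Grassmannians}\label{secgr}

In this section, $C$ is generic and $g$ is large. We first show that a degenerate map becomes non-degenerate in a subvariety to which Proposition \ref{main} still applies.

\begin{lemma}\label{env}
Fix $N$, $A$ and an integer $e\ge2\,N!(1+6A)^{N-1}$. Let $f:C\to\PP^N$ be non-constant of degree at most $Ag$. Then $f$ is an $e$-non-degenerate map to a subvariety $Y\subset\PP^N$ with $f(C)\not\subset\operatorname{Sing}Y$. Moreover, $Y$ has a resolution $\widetilde Y$, dominating the Nash blow-up and isomorphic to $Y$ over the smooth locus, such that $T:=f^*T_{\widetilde Y}$ satisfies
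$$\mu_{\min}(T)\ge g-O(1).$$
The implied constant depends only on $N$, $A$ and $e$.
\end{lemma}

\begin{proof}
Start with $Y=\PP^N$. If $f(C)$ lies in $\operatorname{Sing}Y$ or in a proper section of $Y$ by a hypersurface of degree $e$, replace $Y$ by a component of that locus containing $f(C)$. The process stops after fewer than $N$ steps, and $\deg Y$ remains bounded.

So $Y$ is defined over an algebraically closed field $\Bbbk$ of bounded transcendence degree, and we choose $\widetilde Y$ over $\Bbbk$. By Remark \ref{facts}(1), \eqref{eqcount} and Proposition \ref{main}, $h^1(T)=O(1)$. Now apply Riemann--Roch to the quotients of $T$.
\end{proof}

Let $\mathcal E$ be a bundle on $\widetilde Y$ and $W\subset H^0(\mathcal E)$. The order of vanishing on $\widetilde Y$ defines a finite filtration of $W\otimes\cO_C$ by subbundles $W^j$, the kernels of the maps to the pullbacks of the jet bundles. Here $W^0=W\otimes\cO_C$ and
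\begin{equation}\label{eqfil}
W^j/W^{j+1}\subset S^jT^*\otimes f^*\mathcal E.
\end{equation}

From now on, constants depend only on a fixed integer $k$. Let $V\subset H^0(E)$ generate a bundle $E$ on $C$, with $\dim V\le k$. The exact sequence
\begin{equation}\label{eqM}
0\lra M\lra V\otimes\cO_C\lra E\lra0
\end{equation}
defines a map $f$ from $C$ to a Grassmannian $\Gr$, with $f^*T_{\Gr}=M^*\otimes E$ (see, for example, \cite[Section 1]{bmno}). We apply Lemma \ref{env} in the Pl\"ucker embedding. Since $\Gr$ is cut out by quadrics, we have $Y\subset\Gr$.

\begin{lemma}\label{coarse}
If $E\ne0$, then $\mu_{\max}(E)\ge\left(1-\frac{\rk E}{\dim V}\right)g-O(1)$.
\end{lemma}

\begin{proof}
We can assume that $\dim V>\rk E$ and $\mu_{\max}(E)\le g$, so that Lemma \ref{env} applies with $A=k$. Taking degrees in \eqref{eqfil} for the tautological quotient bundle gives
$$0\le\mu_{\max}(E)\dim V-(\dim V-\rk E)\,g+O(1).\qedhere$$
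\end{proof}

We say that a bundle has {\it weight} $w$ if all its Harder--Narasimhan slopes are $wg+O(1)$.

\begin{theorem}\label{bn}
Fix $k>r\ge1$, put $h=\gcd(r,k)$, and let $C$ be general of sufficiently large genus. If $C$ has a semistable bundle of rank $r$ and degree $d$ with $h^0\ge k$, then
$$\rho(r,d,k)\ge0\quad\mbox{or}\quad\rho\left(\frac rh,\left\lfloor\frac dh\right\rfloor,\frac kh\right)\ge0.$$
\end{theorem}

\begin{proof}
By Remark \ref{facts}(3), we can take $C$ generic. Write $r=hr_0$, $k=hk_0$ and
$$m_0=k_0-r_0,\qquad\gamma=m_0/k_0,\qquad a=k_0^2+r_0m_0(g-1).$$
Then $\rho(tr_0,d,tk_0)=1+t(k_0d-ta)$. Suppose that $\rho(r,d,k)<0$. Then
\begin{equation}\label{eqmu}
\frac dr<\frac a{k_0r_0}=\gamma g+O(1).
\end{equation}

{\it Step 1: reduction to a stable kernel.} We compare subspaces of sections with subbundles of the kernel, as in \cite[Section 4]{bmno}. Fix a $k$-dimensional space of sections of the given bundle. By \eqref{eqmu} and Lemma \ref{coarse}, each subspace $W$ generates a subsheaf of rank at least $(1-\gamma)\dim W$, and equality holds for the whole space. Let $V$ be a minimal non-zero subspace giving equality, let $E$ be the subsheaf which it generates, and define $M$ by \eqref{eqM}. Put $d'=\deg E$. For some integer $t\ge1$, we have
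\begin{equation}\label{eqt}
\dim V=tk_0,\qquad\rk E=tr_0,\qquad\frac{d'}t\le\frac dh<\frac a{k_0}.
\end{equation}

Let $M'\subset M$ be a non-zero subbundle and $W\subset V$ the span of its fibres. Then $W$ generates a subsheaf of $E$ of rank at most $\dim W-\rk M'$. If $W\ne V$, minimality gives $\rk M'<\gamma\dim W$. In particular, the fibres of $M$ span $V$. The same inequality holds if $W=V$ and $M'\ne M$.

If $M'$ is proper and semistable, we apply Lemma \ref{coarse} to $W^*\subset H^0(M'^*)$. This gives a constant $\epsilon>0$ such that
\begin{equation}\label{eqgap}
\mu(M')\le(\gamma-1-\epsilon)g.
\end{equation}
The same bound follows for all proper non-zero subbundles. On the other hand, $\mu(M)\ge(\gamma-1)g-O(1)$ by \eqref{eqt}. So $M$ is stable, and it has weight $\gamma-1$ by Lemma \ref{coarse}. Since $\mu_{\max}(E)\le d/r$, it follows that $E$ has weight $\gamma$. Moreover,
\begin{equation}\label{eqmax}
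\mu_{\max}(M^*\otimes E)\le\frac dr\cdot\frac{k_0}{m_0}<g-1+\frac{k_0^2}{r_0m_0}.
\end{equation}
As $M$ is stable and its fibres span $V$, we also have:
\begin{equation}\label{eqscalar}
\mbox{every endomorphism of $V$ preserving $M$ is a scalar.}
\end{equation}

{\it Step 2: the stabiliser of $Y$.} Let $Y\subset\Gr$, $\widetilde Y$ and $T$ be given by Lemma \ref{env}, and put $s=\dim Y$. The normal bundle of the smooth locus of $Y$ in $\Gr$ extends to a quotient bundle $\mathcal N$ of the pullback of $T_{\Gr}$ to $\widetilde Y$. Since $M^*\otimes E$ has weight $1$ and $\mu_{\min}(T)\ge g-O(1)$, both $T$ and $f^*\mathcal N$ have weight $1$.

Let $G\subset\operatorname{GL}(V)$ be the identity component of the stabiliser of $Y$, and $\fg$ its Lie algebra. Then $R=\mathfrak{gl}(V)/\fg$ is a subspace of $H^0(\mathcal N)$. For general $x\in C$, let $R^j_x\subset R$ consist of the sections vanishing to order at least $j$ at $y=f(x)$. Taking degrees in \eqref{eqfil} gives
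$$0\le(\dim R/R^1_x-\dim R^2_x)\,g+O(1).$$

Let $\fp_x\subset\mathfrak{gl}(V)$ be the stabiliser of $M_x$, and let $\fn_x=\Hom(E_x,M_x)\subset\fp_x$. These spaces define a filtration of $\mathfrak{gl}(V)\otimes\cO_C$ whose graded pieces have weights $1$, $0$ and $-1$. Denote their images in $R$ by bars. Taking degrees in the image filtration of $R\otimes\cO_C$ gives
$$0\ge(\dim R/\bar\fp_x-\dim\bar\fn_x)\,g-O(1).$$
The vector fields on $\Gr$ defined by $\fp_x$ and $\fn_x$ vanish at $y$ to orders at least $1$ and $2$ respectively. So $\bar\fp_x\subset R^1_x$ and $\bar\fn_x\subset R^2_x$, and for large $g$
$$\dim R/\bar\fp_x\le\dim\bar\fn_x\le\dim R^2_x\le\dim R/R^1_x\le\dim R/\bar\fp_x.$$
All these numbers therefore equal $\rk\mathcal N=\dim\Gr-s$. Hence $Gy$ is open in $Y$, $\dim(\fg\cap\fn_x)=s$ and $\bar\fn_x=R^2_x$.

A projector of $V$ with kernel $M_x$ acts as the radial vector field in an affine chart of $\Gr$ centred at $y$. Its normal component along $Y$ vanishes to order at least $2$ at $y$, so the projector belongs to $\fg+\fn_x$. Adding an element of $\fn_x$ gives another projector with the same kernel. Thus $\fg$ contains a projector $\pi_x$ with kernel $M_x$. The eigenspaces of $\operatorname{ad}\pi_x$ give a grading
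$$\fg=\fg_{-1}\oplus\fg_0\oplus\fg_1,\qquad\fg_{-1}=\fg\cap\fn_x,\qquad\dim\fg_1=\dim\fg_{-1}=s.$$

{\it Step 3: $Y$ is homogeneous under a simple group.} Let $\fu$ be the Lie algebra of the unipotent radical of $G$. Since $\operatorname{ad}\pi_x$ has trace zero on $\fg$ and on the reductive algebra $\fg/\fu$, we have $\dim\fu_1=\dim\fu_{-1}$.

Suppose that this dimension is positive. The graded pieces of the filtration induced on $\fu\otimes\cO_C$ embed in bundles of weights $1$, $0$ and $-1$, and their total degree is zero. So the last piece $\mathcal U\subset E^*\otimes M$ has weight $-1$. By \eqref{eqgap}, the image of $\mathcal U\otimes E\to M$ then has full rank. Since the fibres of $M$ span $V$, this gives $\fu V=V$, contradicting Engel's theorem.

Hence $\fu\subset\fp_x$ for general $x$, and $\fu=0$ by \eqref{eqscalar}. Thus $G$ is reductive. An endomorphism commuting with $\fg$ commutes with all the $\pi_x$, so it is a scalar by \eqref{eqscalar}. Therefore $V$ is irreducible and $\fg=\CC\oplus\fs$ with $\fs$ semisimple.

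Now $V$ is a tensor product of representations of the simple factors of $\fs$, and $\pi_x$ has only two eigenvalues. So $\pi_x$ has a non-zero component in just one factor. The other factors preserve $M_x$, and \eqref{eqscalar} shows that there are none. So $\fs$ is simple. The stabiliser $\fs_{-1}\oplus\fs_0$ of $y$ is parabolic, so $Gy$ is closed and equals $Y$.

In particular, $Y$ is smooth and, in a suitable basis of $V$, defined over $\overline{\mathbb Q}$. Proposition \ref{main} now applies with $c=0$ and gives $H^1(T)=0$. By \eqref{eqscalar}, $\fs$ injects into $H^0(T)$. Using \eqref{eqmax}, we obtain
\begin{equation}\label{eqfin}
\dim\fs\le\chi(T)<\frac{k_0^2}{r_0m_0}\,s.
\end{equation}

{\it Step 4: conclusion.} The irreducible representations of simple Lie algebras on which some semisimple element has exactly two eigenvalues are classified in \cite{sa} and \cite[1.3.9]{de}. Up to isomorphism, the possibilities are as follows.
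\begin{enumerate}
\item[(a)] $\fs=\mathfrak{sl}(V)$ and $Y=\Gr$.
\item[(b)] $\fs=\mathfrak{sl}_{s+1}$, $V=\bigwedge^j\CC^{s+1}$ with $2\le j\le s-1$, and $Y=\PP^s$.
\item[(c)] $\fs=\mathfrak{so}_{s+2}$ with $s\ge5$, $V$ is a spin or half-spin representation, and $Y$ is a quadric.
\item[(d)] $\fs=\mathfrak{so}(V)$ and $Y$ is a component of the variety of isotropic subspaces of half dimension.
\item[(e)] $\fs=\mathfrak{sp}(V)$ and $Y$ is the Lagrangian Grassmannian.
\end{enumerate}
In case (b),
$$\frac{k_0^2}{r_0m_0}=\frac{(s+1)^2}{j(s+1-j)}\le\frac{(s+1)^2}{2(s-1)}\le s+2=\frac{\dim\fs}s,$$
which contradicts \eqref{eqfin}. In cases (c), (d) and (e), we have $r_0=m_0=1$ and $k_0=2$, so \eqref{eqfin} requires $\dim\fs<4s$. This fails in (c), where $\dim\fs=\binom{s+2}2$, and in (d), where $\dim\fs=t(2t-1)$ and $s=\binom t2$.

In case (a), the first inequality of \eqref{eqfin} says that $t(k_0d'-ta)\ge-1$. By \eqref{eqt}, this forces $t=1$ and $\rho(r_0,d',k_0)=0$. Since $d'\le\lfloor d/h\rfloor$, the second alternative of the theorem holds.

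In case (e), we have $T=S^2E$ and $a=g+3$. The first inequality of \eqref{eqfin} becomes
$$2d'\ge t(g+3)-\frac{2t}{t+1}.$$
By \eqref{eqt}, $2d'=t(g+3)-1$. So $g$ is even and $d/h\ge d'/t\ge g/2+1$. Since $\rho(1,g/2+1,2)=0$, the second alternative holds again.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ac} E. Arbarello and M. Cornalba, `Su una congettura di Petri', {\em Comment. Math. Helv.} {\bf 56} (1981), 1--38.

\bibitem{acgh} E. Arbarello, M. Cornalba, P. A. Griffiths and J. Harris, {\em Geometry of algebraic curves}, Vol. I, Springer, 1985.

\bibitem{bf} B. Bakker and G. Farkas, `The Mercat conjecture for stable rank 2 vector bundles on generic curves', {\em Amer. J. Math.} {\bf 140} (2018), 1277--1295.

\bibitem{bm} F. Bogomolov and M. McQuillan, `Rational curves on foliated varieties', {\em Foliation theory in algebraic geometry}, Springer, 2016, 21--51.

\bibitem{bo} J.-B. Bost, `Algebraic leaves of algebraic foliations over number fields', {\em Publ. Math. IH\'ES} {\bf 93} (2001), 161--221.

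\bibitem{bdpp} S. Boucksom, J.-P. Demailly, M. P\u aun and T. Peternell, `The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension', {\em J. Algebraic Geom.} {\bf 22} (2013), 201--248.

\bibitem{bmno} L. Brambila-Paz, O. Mata-Guti\'errez, P. E. Newstead and A. Ortega, `Generated coherent systems and a conjecture of D. C. Butler', {\em Internat. J. Math.} {\bf 30} (2019).

\bibitem{cp} F. Campana and M. P\u aun, `Foliations with positive slopes and birational stability of orbifold cotangent bundles', {\em Publ. Math. IH\'ES} {\bf 129} (2019), 1--49.

\bibitem{cl1} A. Cela and C. Lian, `A Brill--Noether theorem for (toric) surfaces', arXiv:2503.18905.

\bibitem{cl2} A. Cela and C. Lian, `Brill--Noether existence with secants', arXiv:2609.26713.

\bibitem{dw} D. L. DeGeorge and N. R. Wallach, `Limit formulas for multiplicities in $L^2(\Gamma\backslash G)$', {\em Ann. of Math.} {\bf 107} (1978), 133--150.

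\bibitem{de} P. Deligne, `Vari\'et\'es de Shimura: interpr\'etation modulaire, et techniques de construction de mod\`eles canoniques', {\em Proc. Sympos. Pure Math.} {\bf 33}, Part 2 (1979), 247--289.

\bibitem{do} S. K. Donaldson, `A new proof of a theorem of Narasimhan and Seshadri', {\em J. Differential Geom.} {\bf 18} (1983), 269--277.

\bibitem{fa} G. Farkas, `Higher ramification and varieties of secant divisors on the generic curve', {\em J. London Math. Soc.} {\bf 78} (2008), 418--440.

\bibitem{fl} S. Feyzbakhsh and C. Li, `Higher rank Clifford indices of curves on a K3 surface', {\em Selecta Math.} {\bf 27} (2021).

\bibitem{gi} D. Gieseker, `Stable curves and special divisors: Petri's conjecture', {\em Invent. Math.} {\bf 66} (1982), 251--275.

\bibitem{gh} P. Griffiths and J. Harris, `On the variety of special linear systems on a general algebraic curve', {\em Duke Math. J.} {\bf 47} (1980), 233--272.

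\bibitem{jlr} E. Jovinelly, B. Lehmann and E. Riedl, `Free curves and fundamental groups', arXiv:2510.27031.

\bibitem{ks} M. G. Katz and S. Sabourau, `Logarithmic systolic growth for hyperbolic surfaces in every genus', {\em Proc. Amer. Math. Soc.} {\bf 153} (2025); arXiv:2407.02041.

\bibitem{kst} S. Kebekus, L. Sol\'a Conde and M. Toma, `Rationally connected foliations after Bogomolov and McQuillan', {\em J. Algebraic Geom.} {\bf 16} (2007), 65--81.

\bibitem{ko} J. Koll\'ar, {\em Rational curves on algebraic varieties}, Springer, 1996.

\bibitem{ll} A. Landesman and D. Litt, `Geometric local systems on very general curves and isomonodromy', {\em J. Amer. Math. Soc.} {\bf 37} (2024), 683--729.

\bibitem{la} R. Lazarsfeld, {\em Positivity in algebraic geometry}, I and II, Springer, 2004.

\bibitem{lrt} B. Lehmann, E. Riedl and S. Tanimoto, `Non-free sections of Fano fibrations', arXiv:2301.01695.

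\bibitem{lx} B. Lehmann and J. Xiao, `Positivity functions for curves on algebraic varieties', {\em Algebra Number Theory} {\bf 13} (2019), 1243--1279.

\bibitem{li} C. Lian, `General curves on smooth quadric hypersurfaces', arXiv:2611.23141.

\bibitem{mr} V. B. Mehta and A. Ramanathan, `Semistable sheaves on projective varieties and their restriction to curves', {\em Math. Ann.} {\bf 258} (1982), 213--224.

\bibitem{ne} P. E. Newstead, `Higher rank Brill--Noether theory and coherent systems: open questions', arXiv:2108.08169.

\bibitem{pw} T. Peternell and J. A. Wi\'sniewski, `On stability of tangent bundles of Fano manifolds with $b_2=1$', {\em J. Algebraic Geom.} {\bf 4} (1995), 363--384.

\bibitem{sa} I. Satake, `Holomorphic imbeddings of symmetric domains into a Siegel space', {\em Amer. J. Math.} {\bf 87} (1965), 425--461.

\bibitem{su} X. Sun, `Remarks on semistability of $G$-bundles in positive characteristic', {\em Compositio Math.} {\bf 119} (1999), 41--52.

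\end{thebibliography}
\end{document}
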